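\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\N{\mathbb N}
\def\E{\mathbb E}
\def\Pr{\mathbb P}
\def\I{\mathbb I}
\def\cL{\mathcal L}
\def\cW{\mathcal W}
\def\cT{\mathcal T}
\def\cA{\mathcal A}
\def\sC{\mathscr C}
\def\fg{\mathfrak g}
\def\sv{\mathsf v}
\def\su{\mathsf u}
\def\sy{\mathsf y}
\def\eps{\varepsilon}
\def\p{\partial}
\def\dif{\mathrm d}
\def\e{\mathrm e}
\def\Ad{\mathrm{Ad}}
\def\id{\mathrm{id}}
\newcommand{\wt}[1]{\langle #1\rangle}
\allowdisplaybreaks

\begin{document}

\title{A sharp H\"ormander theorem for nonlocal operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cL$ be the generator of the equation $\dif X=b(X)\dif t+\sigma(X_-)\dif L$, where $b,\sigma$ are smooth and $L$ is an isotropic $\alpha$-stable process. We show that the right H\"ormander condition for $\cL$ involves, besides $b$ and the fields $A=\sigma z$, all the fields $(\nabla A)^{n-1}A$. If this condition holds at the starting point, then the heat kernel exists and is $L^1$-continuous there. For analytic coefficients the condition is also necessary. For $C_b^\infty$-coefficients, its uniform version of weighted order $r$ is equivalent to
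$$
\|P_tf\|_{\sC^{\alpha+\alpha/r}}\le Ct^{-r-1}\|f\|_\infty,\qquad t\in(0,1],
$$
and the H\"older--Zygmund exponent $\alpha+\alpha/r$ cannot be raised in general. If $\sigma$ is constant or the jumps are truncated, the kernel is smooth and each derivative costs $t^{-r/\alpha}$, which is optimal. Without such a restriction the kernel may be unbounded. This answers a question of X.~Zhang in the negative.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
By H\"ormander's theorem \cite{Ho}, a degenerate diffusion has a smooth transition density when the Lie brackets of its vector fields span the space. We study the corresponding problem for
\begin{equation}\label{op}
\cL f(x):=\mathrm{p.v.}\int_{\R^m}\big(f(x+\sigma(x)z)-f(x)\big)\nu(\dif z)+b(x)\cdot\nabla f(x),
\end{equation}
where $b:\R^d\to\R^d$ and $\sigma:\R^d\to\R^{d\times m}$ are smooth. The main case is
$$
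\nu(\dif z)=\nu_\alpha(\dif z):=|z|^{-m-\alpha}\dif z,\qquad\alpha\in(0,2).
$$
The operator $\cL$ generates the solution of
\begin{equation}\label{sde}
\dif X_t=b(X_t)\dif t+\sigma(X_{t-})\dif L_t,\qquad X_0=x,
\end{equation}
where $L$ is a L\'evy process with L\'evy measure $\nu$. We write $P_t(x,\cdot)$ for the law of $X_t=X_t(x)$, and $\rho_t(x,\cdot)$ for its density when there is one.

Put $B_1=\sigma$ and $B_{j+1}=[b,B_j]$, column by column. For $\nu=\nu_\alpha$, Zhang \cite{Zh1} proved that $\rho_t(x,\cdot)$ exists and is $L^1$-continuous in $(t,x)$ if the columns of the $B_j$ span $\R^d$ at every point. He proved that $\rho$ is smooth if $\sigma$ is constant and
\begin{equation}\label{ZUH}
\inf_{x}\inf_{|u|=1}\sum_{j=1}^{j_0}|u^*B_j(x)|^2>0\quad\text{for some }j_0,
\end{equation}
and he asked whether smoothness persists for non-constant $\sigma$.

Additive noise was studied further in \cite{DPSZ,SZ}, and multiplicative noise in \cite{Zh2}. The most general results we know of are due to Hao, Peng and Zhang \cite{HPZ}, who use all brackets of $b$ and the columns of $\sigma$. They obtain a smooth kernel when the jumps are bounded and invertible and brackets of bounded length span at each point. When large jumps are present, \cite{Zh2} and \cite{HPZ} assume a uniform condition and show that $P_tf$ is H\"older continuous of order $\alpha+\eps$. Neither $\eps$ nor the singularity in $t$ is identified.

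In this paper we find the bracket condition that is both sufficient and necessary, determine the exponents, and answer Zhang's question.

\subsection{Main results}
For $z\in\R^m$ let $A_z(x):=\sigma(x)z$ and $\gamma_z(x):=x+A_z(x)$. Define vector fields $V_\beta$, $\beta\in\N_0^m$, by
\begin{equation}\label{Vb}
V_0:=b,\qquad \sum_{|\beta|=n}z^\beta V_\beta:=(\nabla A_z)^{n-1}A_z,\quad n\ge1 .
\end{equation}
The $V_\beta$ with $|\beta|=1$ are the columns of $\sigma$. We call $\beta$ a letter and give it the weight $\wt\beta:=|\beta|$ if $\beta\ne0$, and $\wt0:=\alpha$. For a word $w=(\beta_1,\dots,\beta_k)$ put
$$
\wt w:=\wt{\beta_1}+\dots+\wt{\beta_k},\qquad V_w:=[V_{\beta_1},[\dots,[V_{\beta_{k-1}},V_{\beta_k}]\dots]].
$$
For $r\geq1$, let $\cW_r$ be the finite set of nonempty words with $\wt w\le r$ and $\beta_k\neq0$. The \emph{order} at $x$ is
$$
r(x):=\min\big\{r\ge1:\ \mathrm{span}\{V_w(x):w\in\cW_r\}=\R^d\big\},\qquad\min\emptyset:=\infty.
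$$
To measure how fast the process forgets its starting point, we use the total variation distance and set
$$
\Lambda_t(x):=\inf\big\{|x'-x|:\ \|P_t(x,\cdot)-P_t(x',\cdot)\|\ge\tfrac12\big\}.
$$

\begin{theorem}\label{T1}
Let $\nu=\nu_\alpha$, and let $b,\sigma$ be smooth with bounded first derivatives.
\begin{enumerate}[\rm(i)]
\item If $r(x)<\infty$, then $P_t(x,\cdot)$ has a density for every $t>0$. The map $(t,x)\mapsto\rho_t(x,\cdot)\in L^1(\R^d)$ is continuous on the open set $(0,\infty)\times\{r(\cdot)<\infty\}$.
\item If $r(x)=\infty$ and $b,\sigma$ are real analytic near $x$, then for all small $t>0$ the law $P_t(x,\cdot)$ has no density, and $P_tf$ is discontinuous at $x$ for some bounded Borel $f$.
\item As $t\downarrow0$, we have $\Lambda_t(x)\asymp t^{r(x)/\alpha}$ if $r(x)<\infty$, and $\Lambda_t(x)=O(t^N)$ for every $N$ if $r(x)=\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}\rm
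For analytic coefficients, the condition $r(x)<\infty$ is thus equivalent to the existence of $\rho_t(x,\cdot)$ for all $t>0$, and also to the strong Feller property at $x$. It is strictly weaker than the conditions of \cite{Zh1,HPZ}. For example, let $m=1$, $b=0$ and $\sigma(x)=(1,x_1,\dots,x_{d-1})^*$. All the usual brackets vanish, but $V_1,\dots,V_d$ form a unipotent triangular matrix, so $r(x)\le d$ everywhere. Some hypothesis like analyticity is needed in (ii), since a drift can carry the process away from an isolated point at which $\sigma$ is flat. Part (iii) is the converse that holds for all smooth coefficients.
\end{remark}

The uniform version of our condition is
\begin{equation}\tag{\textbf{UH}$_r$}
\inf_{x\in\R^d}\inf_{|u|=1}\sum_{w\in\cW_r}|u\cdot V_w(x)|^2>0 .
\end{equation}
Condition \eqref{ZUH} implies (\textbf{UH}$_r$) with $r=1+(j_0-1)\alpha$.

To treat truncated and untruncated noise together, we assume throughout that
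\begin{equation}\tag{\textbf{A}}
\nu(\dif z)=c_01_{|z|\le R}|z|^{-m-\alpha}\dif z+\nu_1(\dif z),\qquad c_0,R\in(0,\infty),\quad\nu_1\text{ finite}.
\end{equation}
Here $L$ is the sum of a symmetric pure jump process and an independent compound Poisson process with intensity $\nu_1$. For smoothness we need one more assumption.

\smallskip\noindent
(\textbf D) Either $\sigma$ is constant, or $\nu$ has compact support and the operator norm of $\nabla A_z(x)$ is bounded by a constant less than $1$ for $x\in\R^d$, $z\in\mathrm{supp}\,\nu$.

\begin{theorem}\label{T2}
Let $b,\sigma\in C_b^\infty$, and assume {\rm(\textbf D)}.
\begin{enumerate}[\rm(i)]
\item Under {\rm(\textbf{UH}$_r$)}, $\rho$ is smooth on $(0,\infty)\times\R^d\times\R^d$, $\rho_t\in C_b^\infty(\R^{2d})$ for each $t>0$, and
\begin{equation}\label{ker}
\sup_x\|\nabla_x^k\nabla_y^l\rho_t(x,\cdot)\|_{L^1}\le C_{k,l}\,t^{-(k+l)r/\alpha},\qquad t\in(0,1],\ k,l\in\N_0.
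\end{equation}
Conversely, \eqref{ker} with $(k,l)=(1,0)$ implies {\rm(\textbf{UH}$_r$)}.
\item If $\nu$ has compact support and $\sup_xr(x)<\infty$, then $\rho$ is smooth on $(0,\infty)\times\R^d\times\R^d$.
\end{enumerate}
\end{theorem}

The next theorem concerns the untruncated operator with arbitrary $\sigma$. We write $\sC^\theta$ for the H\"older--Zygmund space of order $\theta$.

\begin{theorem}\label{T3}
Let $\nu=\nu_\alpha$, $b,\sigma\in C_b^\infty$ and $r\ge1$. Consider the estimate
\begin{equation}\label{hol}
\|P_tf\|_{\sC^\theta}\le Ct^{-\theta r/\alpha}\|f\|_\infty,\qquad t\in(0,1],\ f\text{ bounded Borel}.
\end{equation}
If {\rm(\textbf{UH}$_r$)} holds, then \eqref{hol} holds for all $\theta\in(0,\alpha+\alpha/r]$. If \eqref{hol} holds for one $\theta>0$, then {\rm(\textbf{UH}$_r$)} holds.
\end{theorem}

Our last theorem shows that these results cannot be upgraded to smoothness in general. In particular, neither the constancy of $\sigma$ nor the uniformity in \eqref{ZUH} can be removed from the smoothness theorem of \cite{Zh1}.

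\begin{theorem}\label{T4}
Let $\alpha\in(0,2)$ and $\nu=\nu_\alpha$. There are examples with $m=d$ and $b,\sigma\in C_b^\infty$ of each of the following kinds.
\begin{enumerate}[\rm(i)]
\item $d=4$, and {\rm(\textbf{UH}$_r$)} holds with $r=k+\alpha$ for a prescribed $k\in\N$. For no $t>0$ and no $\theta>\alpha+\alpha/r$ does $P_t$ map $C_b$ into $\sC^\theta$. If $k=1$, then \eqref{ZUH} holds.
\item $d=3$ and \eqref{ZUH} holds. For every $t>0$, the density $\rho_t(0,\cdot)$ is essentially unbounded near $0$.
\item $d=2$, $\sigma$ is constant, and $B_1,B_2$ span $\R^2$ at every point. For every $t>0$, $\rho_t(0,\cdot)\notin C^2$.
\end{enumerate}
\end{theorem}

\begin{remark}\rm
Unlike \cite{HPZ}, we consider neither a Brownian part nor jump coefficients that are nonlinear in $z$. We also do not determine the optimal regularity in $y$ when (\textbf D) fails.
\end{remark}

\subsection{Arguments and Related results}
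The proofs in \cite{Zh1,Zh2,HPZ} bound the inverse of a Malliavin matrix by Norris-type estimates, which lose powers of $t$. We work instead at a single scale. In time $t=\delta^\alpha$, with probability bounded below, the noise makes a fixed pattern of jumps of size about $\delta$. Integration by parts in these finitely many jumps gives
$$
\|P_t\nabla g\|_\infty\le(1-c)\|\nabla g\|_\infty+Ct^{-r/\alpha}\|g\|_\infty .
$$
The semigroup property then removes the first term on the right with no loss in the exponent. The converse statements come from the expansion that is used to choose the pattern.

Several ingredients are borrowed. The inequality above is of the kind introduced by Doeblin and Fortet \cite{DF}. Integration by parts in jump sizes is due to Bismut \cite{Bi}, and the use of a variation that only approximately matches the desired direction follows Hairer and Mattingly \cite{HM}. Expansion on a free nilpotent group is the method of Rothschild and Stein \cite{RS} and of Kusuoka and Stroock \cite{KS}. Lemma \ref{span} is a maximal rank argument from control theory \cite{SJ}. The endpoint in Theorem \ref{T3} uses Lunardi's interpolation argument \cite{Lu1}.

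The fields \eqref{Vb} are, up to sign, the Taylor coefficients of $(\nabla\gamma_z)^{-1}\,z\cdot\p_z\gamma_z$. Our condition is therefore a version with drift of the curvature condition of Christ, Nagel, Stein and Wainger \cite{CNSW} for Radon transforms. Degenerate jump processes, including ones whose jumps lie on curves, were studied by L\'eandre \cite{Le1,Le2}. Bouleau and Denis \cite{BD} gave an example in which jumps produce a density although H\"ormander's condition fails. Picard and Savona \cite{PS} showed, for nondegenerate equations on manifolds, that large jumps can destroy smoothness. Gradient bounds with the scaling rate were known in special cases, for instance for nondegenerate noise \cite{WXZ} and for certain Hamiltonian systems \cite{HZ}.

\subsection{Layout and Notations}
Section 2 contains the algebraic and stochastic expansions and three auxiliary lemmas. Section 3 contains the main estimate and its converse. Theorem \ref{T1} is proved in Section 4, Theorems \ref{T2} and \ref{T3} in Section 5, and Theorem \ref{T4} in Section 6. We use the following notation.
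\begin{itemize}
\item $(\nabla V)_{ij}=\p_jV^i$ and $[V,V']=(\nabla V')V-(\nabla V)V'$. An asterisk as in $u^*$ denotes the transpose, except in $\Phi^*V$ below.
\item $\Phi^*V$ is the pull-back: $V\circ\Phi$ for a function, and $(\nabla\Phi)^{-1}V\circ\Phi$ for a vector field. The Lie derivative along $Z$ is $\mathscr L_Z$.
\item $C_b^\infty$ consists of the smooth maps that are bounded together with all their derivatives.
\item $[F]_k$ is the largest supremum norm of a $k$-th order partial derivative of a component of $F$, and $\|F\|_k:=\max_{j\le k}[F]_j$.
\item $\|\mu-\mu'\|:=\sup_A|\mu(A)-\mu'(A)|$, and $e_\xi(x):=\e^{\mathrm i\xi\cdot x}$.
\item Constants $C$, $c$, and those implied by $O(\cdot)$, may change from line to line.
\end{itemize}

\section{Preliminaries}

In this section $b,\sigma\in C_b^\infty$ unless otherwise stated. We use two standard facts. First, under (\textbf D) the maps $X_t(\cdot)$ form a flow of $C^\infty$-diffeomorphisms, and for $p\geq2$, $j\ge1$ and $t\le1$,
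\begin{equation}\label{flow}
\sup_x\E|(\nabla X_t(x))^{-1}|^p\le C,\qquad\sup_x\E|\nabla^j(X_t-\id)(x)|^p\le Ct
\end{equation}
(see \cite{FK,Ku}; for constant $\sigma$ this is a statement about an ODE). Second, It\^o's formula for a bump function gives, for any $a>0$,
\begin{equation}\label{exit}
\sup_x\Pr\Big(\sup_{s\le t}|X_s(x)-x|\ge a\Big)\le C_at .
\end{equation}

\subsection{A nilpotent algebra}
Fix $r\ge1$. Let $r'$ be the smallest weight of a word that is larger than $r$. Then $r<r'\le\lfloor r\rfloor+1$.

Let $\cA$ be the real unital associative algebra freely generated by symbols $\sv_\beta$, $\beta\in\N_0^m$, modulo all words of weight larger than $r$. It has finite dimension, and we give it a Euclidean norm. Let $\fg\subset\cA$ be the Lie algebra generated by the $\sv_\beta$. Define brackets $\sv_w$ in the same way as $V_w$. Then $\fg_0:=\mathrm{span}\{\sv_w:w\in\cW_r\}$ is an ideal, and $\fg=\fg_0+\R\sv_0$. The group $G:=\exp\fg$ is closed in $\cA$, and $\exp\fg_0$ is a closed normal subgroup. We write $G_s:=\e^{s\sv_0}\exp\fg_0$ and $\Ad_ga:=gag^{-1}$.

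For small $z$ put
$$
Y_z:=(\I+\nabla A_z)^{-1}A_z=\sum_{\beta\ne0}(-1)^{|\beta|-1}z^\beta V_\beta .
$$
Since $Y_{sz}=(\nabla\gamma_{sz})^{-1}s\p_s\gamma_{sz}$, we have, for functions and for vector fields,
\begin{equation}\label{pull}
s\p_s\,\gamma_{sz}^*V=\mathscr L_{Y_{sz}}\gamma_{sz}^*V .
\end{equation}
We imitate this in $\cA$. Define $\sy(z)\in\fg_0$ and $U(z)\in\exp\fg_0$ by
\begin{equation}\label{U}
\sy(z):=\sum_{1\le|\beta|\le r}(-1)^{|\beta|-1}z^\beta\sv_\beta,\qquad s\p_sU(sz)=\sy(sz)U(sz),\quad U(0)=1.
\end{equation}
Then $U(z)=1+\sum_{1\le|\beta|\le r}z^\beta\su_\beta$, where $\su_\beta$ is homogeneous of weight $|\beta|$, and $\su_\beta=\sv_\beta$ if $|\beta|=1$. We put $\su_0:=\sv_0$.

For $\delta\in(0,1]$, define a linear map $\pi_\delta$ from $\cA$ to differential operators by
$$
\pi_\delta(\sv_{\beta_1}\cdots\sv_{\beta_k}):=\delta^{\wt w}\mathscr L_{V_{\beta_1}}\cdots\mathscr L_{V_{\beta_k}},\qquad w=(\beta_1,\dots,\beta_k),\ \wt w\le r.
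$$
If $a\in\fg$, then $\pi_\delta(a)$ is the Lie derivative along a vector field $a^\delta$. For $w\in\cW_r$ we have $(\sv_w)^\delta=\delta^{\wt w}V_w$.

Call $V$ \emph{admissible} if it is a vector field in $C_b^\infty$ or a function with gradient in $C_b^\infty$. For such $V$, the following hold in the supremum norm as $\delta\to0$, uniformly for $a,a'\in\cA$, $h\in\fg$, $g\in G$ and $z$ in bounded sets:
\begin{gather}
\pi_\delta(a)\pi_\delta(a')V=\pi_\delta(aa')V+O(\delta^{r'}),\qquad\pi_\delta(g)h^\delta=(\Ad_gh)^\delta+O(\delta^{r'}),\label{hom}\\
\gamma_{\delta z}^*V=\pi_\delta(U(z))V+O(|\delta z|^{\lfloor r\rfloor+1}),\qquad Y_{\delta z}=\sy(z)^\delta+O(\delta^{r'}).\label{tay}
\end{gather}
Indeed, in \eqref{hom} the two sides differ by terms of weight at least $r'$. For the second formula we also use $\Ad_{\exp a}=\exp(\mathrm{ad}\,a)$. The first formula in \eqref{tay} follows by comparing Taylor coefficients in \eqref{pull} and \eqref{U}, and the second from the series for $Y_z$.

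\begin{lemma}\label{span}
There are $n\in\N$, times $0=s_0<s_1<\dots<s_n<1$ and $z_1,\dots,z_n\in\R^m$ with $0<|z_i|<1$ such that the vectors $\Ad_{g_i}\sy(z_i)$, $1\le i\le n$, span $\fg_0$, where
\begin{equation}\label{gi}
g_i:=\e^{(s_1-s_0)\sv_0}U(z_1)\e^{(s_2-s_1)\sv_0}\cdots U(z_{i-1})\e^{(s_i-s_{i-1})\sv_0}.
\end{equation}
\end{lemma}
\begin{proof}
Consider all finite sequences $\kappa=(\tau_1,z_1,\dots,\tau_n,z_n)$ with $\tau_i=s_i-s_{i-1}>0$ and $z_i\ne0$, with no bound on their size. Let $E(\kappa)$ be the span of the vectors in question, and let $g(\kappa):=g_nU(z_n)$. Under concatenation,
\begin{equation}\label{conc}
E(\kappa\kappa')=E(\kappa)+\Ad_{g(\kappa)}E(\kappa').
\end{equation}
So the sum $E$ of all the spaces $E(\kappa)$ is invariant under $\Ad_{\e^{\tau\sv_0}U(z)}$. By continuity, $E$ is invariant under $\Ad_{\e^{\tau\sv_0}}$ and $\Ad_{U(z)}$ separately, and it contains every $\sy(z)$. Differentiating and using \eqref{U}, we see that $E$ is invariant under $\mathrm{ad}\,\sv_0$ and $\mathrm{ad}\,\sy(z)$. Comparing coefficients in $z$, we find that $E$ contains $\sv_\beta$ for $\beta\ne0$ and is invariant under every $\mathrm{ad}\,\sv_\beta$. Hence $E=\fg_0$.

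Choose $\kappa$ with $\dim E(\kappa)$ maximal. By \eqref{conc}, $\Ad_{g(\kappa)}E(\kappa')\subset E(\kappa)$ for all $\kappa'$. Thus $E(\kappa)=\fg_0$. Finally, the automorphism $\sv_\beta\mapsto\lambda^{\wt\beta}\sv_\beta$ of $\cA$ replaces $(s_i,z_i)$ by $(\lambda^\alpha s_i,\lambda z_i)$. Take $\lambda$ small.
\end{proof}

\subsection{Stochastic Taylor expansion}
For $\eta>0$ let $L^\eta$ be the symmetric pure jump L\'evy process with L\'evy measure $c_01_{|z|\le\eta}|z|^{-m-\alpha}\dif z$. If $\delta\eta\le R$, the process $(\delta^{-1}L_{\delta^\alpha s})_{s\le1}$ is the sum of three independent parts: a copy of $L^\eta$, a compound Poisson process with intensity
\begin{equation}\label{mid}
c_01_{\eta<|z|\le R/\delta}|z|^{-m-\alpha}\dif z,
\end{equation}
and a compound Poisson process with total rate $\delta^\alpha\nu_1(\R^m)$.

Fix $\eta>0$ and $n\ge0$. For deterministic $0<s_1<\dots<s_n<1$ and $|z_i|\le1$, put
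$$
\ell_s:=L^\eta_s+\sum_{i=1}^nz_i1_{s\ge s_i}.
$$
For small $\delta$, let $\Phi_s$, $s\le1$, be the flow of diffeomorphisms that solves
$$
\dif\Phi_s=\delta^\alpha b(\Phi_s)\dif s+\delta\sigma(\Phi_{s-})\dif\ell_s,\qquad\Phi_0=\id.
$$
Put $J_s:=\nabla\Phi_s(x)$. Burkholder's and Gronwall's inequalities show that $\sup_s(|J_s|+|J_s^{-1}|)$ has all moments, and that $\|J_1-\I\|_{L^2}\le C\delta^{\alpha\wedge1}$. These bounds are uniform in $x$, $\delta$ and $(s_i,z_i)$.

Let $\ell^0_s:=s$, let $\ell^\beta$ for $|\beta|=1$ be the components of $\ell$, and let $\ell_s^\beta:=\sum_{u\le s}(\Delta\ell_u)^\beta$ for $|\beta|\ge2$. Define an $\cA$-valued process by
$$
S_s=1+\sum_{\wt\beta\le r}\int_0^sS_{u-}\su_\beta\,\dif\ell_u^\beta .
$$
Its coordinates are finite sums of iterated integrals, and it depends on neither $x$ nor $\delta$. We write $S^\eta$ for $S$ when $n=0$.

If the jumps of $L^\eta$ smaller than $\eps$ are removed, then $S_s$ becomes a finite product of factors $\e^{\tau\sv_0}$ and $U(z)$. The iterated integrals converge in $L^2$ as $\eps\to0$, so $S_s\in G_s$. In the same way,
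\begin{equation}\label{small}
\sup_{s\le1}|S^\eta_s-\e^{s\sv_0}|\to0\quad\text{in probability as }\eta\to0.
\end{equation}

\begin{lemma}\label{stay}
For admissible $V$ and small $\delta$, uniformly in $x$ and $(s_i,z_i)$,
$$
\mathcal E(V):=\Big\|\sup_{s\le1}\big|\Phi_s^*V(x)-\pi_\delta(S_s)V(x)\big|\Big\|_{L^2}\le C\delta^{r'}.
$$
\end{lemma}
\begin{proof}
Put $\cT_\beta:=\pi_1(\su_\beta)$, so that $\cT_\beta V\in C_b^\infty$. At a jump of $\ell$ we have $\Phi_u^*V=\Phi_{u-}^*\gamma^*_{\delta\Delta\ell_u}V$. It\^o's formula for $V(\Phi_s)$ or $J_s^{-1}V(\Phi_s)$, together with \eqref{tay}, gives
$$
\Phi_s^*V(x)=V(x)+\sum_{\wt\beta\le r}\delta^{\wt\beta}\int_0^s\Phi_{u-}^*(\cT_\beta V)(x)\,\dif\ell_u^\beta+\mathcal R_s,
$$
where
$$
|\mathcal R_s|\le C\delta^{r'}\Big(1+\sup_u|J_u^{-1}|\Big)\Big(1+\sum_{u\le1}|\Delta\ell_u|^2\Big).
$$
If $\alpha>r$, the drift term is included in $\mathcal R$. By \eqref{hom}, $\pi_\delta(S_s)V(x)$ satisfies the same identity, with $\pi_\delta(S_{u-})$ in place of $\Phi^*_{u-}$ and with a remainder of the same order in $L^2$. Each $\ell^\beta$ is a L\'evy process with bounded jumps plus a deterministic function of bounded variation. Doob's inequality therefore yields
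$$
\mathcal E(V)\le C\sum_{\wt\beta\le r}\delta^{\wt\beta}\mathcal E(\cT_\beta V)+C\delta^{r'}.
$$
We have $\mathcal E(V')\le C$ for every $V'\in C_b^\infty$, and $\wt\beta\ge\alpha\wedge1$. Finitely many iterations finish the proof.
\end{proof}

\subsection{Three auxiliary lemmas}

\begin{lemma}\label{ac}
Let $\nu=\nu_\alpha$, and let $b,\sigma$ be smooth with bounded first derivatives. If a probability measure $\mu$ is absolutely continuous, then so is $\mu P_t$.
\end{lemma}
\begin{proof}
Up to time $t$, the process stays in a large ball with probability close to one. So we may assume that $b,\sigma$ have compact support. Splitting off the large jumps, we write $X_t(\cdot)$ as a finite composition of diffeomorphisms and of maps $\gamma_z$, where each $z$ has an absolutely continuous law. For each $x$, the polynomial $z\mapsto\det\nabla\gamma_z(x)$ equals $1$ at $z=0$, so it is nonzero almost everywhere. By Fubini's theorem, for almost every $z$ the map $\gamma_z$ is a local diffeomorphism at almost every $x$. Preimages of null sets under such a map are null.
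\end{proof}

\begin{lemma}\label{loc}
Assume {\rm(\textbf D)}, with $\nu$ compactly supported. Let $O$ be an open ball with $r(\cdot)\le r$ on $\bar O$. Then there are $\tilde\sigma\in C_b^\infty(\R^d;\R^{d\times(m+d)})$ and a measure $\tilde\nu$ on $\R^{m+d}$ such that $(b,\tilde\sigma,\tilde\nu)$ satisfies {\rm(\textbf A), (\textbf D)} and {\rm(\textbf{UH}$_r$)}. The two solutions of \eqref{sde} can be coupled so that they agree until they leave $O$.
\end{lemma}
\begin{proof}
Take a smooth $\varphi\ge0$ that vanishes exactly on $\bar O$ and equals $1$ outside a compact set. Put $\tilde\sigma:=(\sigma,\eps\varphi\I)$. The fields $V_w$ of $(b,\sigma)$ are among those of $(b,\tilde\sigma)$, and $\tilde\sigma$ has rank $d$ off $\bar O$. So (\textbf{UH}$_r$) follows by compactness.

Choose $c'$ so that $c'1_{|z|\le R}|(z,z')|^{-m-d-\alpha}\dif z\dif z'$ has $z$-marginal $\nu-\nu_1$. Its restriction to $\{|z'|>1\}$ is finite. Push this restriction forward by $(z,z')\mapsto(z,0)$, keep the rest, and add $\nu_1\otimes\delta_0$. The resulting measure $\tilde\nu$ satisfies (\textbf A), and it satisfies (\textbf D) if $\eps$ is small. The first $m$ components of the new noise have the law of $L$, and the others act only outside $O$.
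\end{proof}

\begin{lemma}\label{four}
Assume {\rm(\textbf D)}. Suppose that for every $N$ we have $P_te_\xi(x)=O(|\xi|^{-N})$ as $\xi\to\infty$, locally uniformly in $(t,x)\in(0,\infty)\times\R^d$. Then $\rho$ exists and is smooth in $(t,x,y)$.
\end{lemma}
\begin{proof}
Under (\textbf D), $\cL$ maps $C_b^{k+2}$ boundedly into $C_b^k$. By \eqref{flow}, $P_t$ is bounded on $C_b^k$, locally uniformly in $t$. Since $\p_t^jP_te_\xi=P_t\cL^je_\xi$, all derivatives of $P_te_\xi(x)$ in $(t,x)$ grow at most polynomially in $\xi$, locally uniformly. By the interpolation inequality between $C^0$ and $C^{2j}$ on a ball, the derivatives of order $j$ then decrease rapidly. Fourier inversion gives the claim.
\end{proof}

\section{A Doeblin--Fortet type estimate and its converse}

In this section $b,\sigma\in C_b^\infty$.

\begin{lemma}\label{DFl}
Under {\rm(\textbf{UH}$_r$)} there are $c,t_0\in(0,1)$ and $C$ such that for $g\in C_b^\infty$, $1\le j\le d$ and $t\le t_0$,
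$$
\|P_t\p_jg\|_\infty\le(1-c)[g]_1+Ct^{-r/\alpha}\|g\|_\infty .
$$
\end{lemma}
\begin{proof}
Put $\delta=t^{1/\alpha}$ and fix $x$. No constant below depends on $x$ or $\delta$.

\smallskip\noindent
\textbf{(1)} We first choose a pattern of jumps. Take $n$ from Lemma \ref{span}, and write $\mathbf s=(s_i)$, $\mathbf z=(z_i)$. For a path $\omega:[0,1]\to G$, define $g_i$ as in \eqref{gi}, with $\e^{(s_k-s_{k-1})\sv_0}$ replaced by $\omega(s_{k-1})^{-1}\omega(s_k)$. Consider the linear map
$$
\Gamma(\mathbf s,\mathbf z,\omega):\R^n\to\fg_0,\qquad(a_i)\mapsto\sum_ia_i\Ad_{g_i}\sy(z_i).
$$
It is onto for the configuration of Lemma \ref{span} and $\omega(s)=\e^{s\sv_0}$. Hence there are a closed ball $\mathcal K$ around that configuration and $\eps_0>0$ with the following property. If $(\mathbf s,\mathbf z)\in\mathcal K$ and $\sup_s|\omega(s)-\e^{s\sv_0}|\le\eps_0$, then the right inverse $\Gamma^+:=\Gamma^*(\Gamma\Gamma^*)^{-1}$ exists and
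$$
|\Gamma^+|+|\nabla_{\mathbf z}\Gamma^+|\le C.
$$
We take $\mathcal K$ so small that $0<s_1<\dots<s_n<1$ and $0<|z_i|<1$ on it. By \eqref{small} we can fix $\eta$, smaller than every $|z_i|$ on $\mathcal K$, such that
$$
\Omega_0:=\Big\{\sup_{s\le1}|S_s^\eta-\e^{s\sv_0}|\le\eps_0\Big\}
$$
has probability at least $1/2$. Fix also a smooth function $\psi\not\equiv0$ with $0\le\psi\le1$, supported in the interior of $\mathcal K$.

Decompose the rescaled noise as in Section 2.2. Suppose that the part \eqref{mid} has exactly $n$ jumps, with times $\mathbf s$ and sizes $\mathbf z$, and that the third part has none. In this case put $\chi:=1_{\Omega_0}\psi(\mathbf s,\mathbf z)$. Otherwise put $\chi:=0$. For small $\delta$ and bounded $F$,
\begin{equation}\label{cond}
\E[\chi F(X_t(x))]=\int\E\big[1_{\Omega_0}F(\Phi_1(x))\big]\,\psi_\delta(\mathbf s,\mathbf z)\,\dif\mathbf s\,\dif\mathbf z,
\end{equation}
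where $\psi_\delta:=\e^{-\lambda_\delta}\psi\prod_ic_0|z_i|^{-m-\alpha}$ and $\lambda_\delta$ is the total rate of the two compound Poisson parts. Since $\lambda_\delta$ is bounded, $\E\chi\ge2c$ for some $c>0$.

\smallskip\noindent
\textbf{(2)} We now reproduce the direction $\p_j$ by moving the jumps. Fix $(\mathbf s,\mathbf z)\in\mathcal K$. The map $\Phi_1$ is a composition of the maps $\gamma_{\delta z_i}$ and of flows driven by $L^\eta$. So it is smooth in $\mathbf z$. For $D_i:=z_i\cdot\nabla_{z_i}$, the chain rule gives
$$
D_i\Phi_1(x)=J_1J_{s_i}^{-1}A_{\delta z_i}(\Phi_{s_i-}(x))=J_1\,\Phi_{s_i-}^*Y_{\delta z_i}(x).
$$
Almost surely $S_{s_i-}=g_i$, computed with $\omega=S^\eta$. Apply Lemma \ref{stay} to the fields $V_\beta$ with $1\le|\beta|\le r$, and use \eqref{tay} and \eqref{hom}. We obtain
\begin{equation}\label{col}
\Phi_{s_i-}^*Y_{\delta z_i}(x)=\big(\Ad_{g_i}\sy(z_i)\big)^\delta(x)+\mathcal R_i,\qquad\|\mathcal R_i\|_{L^2}\le C\delta^{r'}.
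\end{equation}
By (\textbf{UH}$_r$), the $j$-th unit vector can be written as $\mathbf e_j=\sum_{w\in\cW_r}k_wV_w(x)$ with $|k_w|\le C$. Put $h:=\sum_wk_w\delta^{-\wt w}\sv_w$. Then $h^\delta(x)=\mathbf e_j$ and $|h|\le C\delta^{-r}$. On $\Omega_0$ define $(a_i):=\Gamma^+(\mathbf s,\mathbf z,S^\eta)h$, so that
\begin{equation}\label{ai}
|a_i|+|\nabla_{\mathbf z}a_i|\le C\delta^{-r}.
\end{equation}
By \eqref{col}, $\sum_ia_iD_i\Phi_1(x)=J_1(\mathbf e_j+\sum_ia_i\mathcal R_i)$ on $\Omega_0$. Therefore
\begin{equation}\label{approx}
\E\Big[1_{\Omega_0}\Big|\sum_ia_iD_i\Phi_1(x)-\mathbf e_j\Big|\Big]\le C\big(\delta^{\alpha\wedge1}+\delta^{r'-r}\big).
\end{equation}

\smallskip\noindent
\textbf{(3)} Take $F=\p_jg$ in \eqref{cond}. By \eqref{approx}, we may replace $(\p_jg)(\Phi_1(x))$ by $\sum_ia_iD_i\big(g(\Phi_1(x))\big)$, with an error of at most $c[g]_1$ when $\delta$ is small. The event $\Omega_0$ does not depend on $\mathbf z$. So we can integrate by parts in $\mathbf z$, and \eqref{ai} gives
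$$
|\E[\chi\,\p_jg(X_t(x))]|\le c[g]_1+C\delta^{-r}\|g\|_\infty .
$$
Adding $|\E[(1-\chi)\p_jg(X_t(x))]|\le(1-2c)[g]_1$ completes the proof.
\end{proof}

Derivatives in the second variable of the kernel are handled by a matrix-valued semigroup. Assume (\textbf D) and fix $l\in\N_0$. For $F=(F_\zeta)_{|\zeta|\le l}$, where $\zeta\in\N_0^d$, put
$$
\mathcal DF:=\sum_{|\zeta|\le l}(-1)^{|\zeta|}\p^\zeta F_\zeta .
$$
Thus $\int\varphi\,\mathcal DF=\int F\cdot j^l\varphi$ for $\varphi\in C_c^\infty$, where $j^l\varphi:=(\p^\zeta\varphi)_{|\zeta|\le l}$.

Let $\Phi$ be an orientation preserving diffeomorphism, and put $\Phi_\#\varphi:=(\varphi/\det\nabla\Phi)\circ\Phi^{-1}$. By the chain rule there is a unique matrix function $M_\Phi$ such that
$$
\det\nabla\Phi\cdot(j^l\Phi_\#\varphi)\circ\Phi=(M_\Phi)^*\,j^l\varphi\quad\text{for all }\varphi.
$$
Its entries are polynomials in $\nabla\Phi,\dots,\nabla^{l+1}\Phi$ and $1/\det\nabla\Phi$. Uniqueness gives $M_{\id}=\I$ and $M_{\Psi\circ\Phi}=M_\Phi\,(M_\Psi\circ\Phi)$. A change of variables gives $(\mathcal DF)\circ\Phi=\mathcal D(M_\Phi\,F\circ\Phi)$. It follows that
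$$
Q_tF(x):=\E\big[M_{X_t}(x)F(X_t(x))\big]
$$
is a semigroup, that $Q_t=P_t$ when $l=0$, and that
\begin{equation}\label{inter}
P_t\mathcal DF=\mathcal DQ_tF .
\end{equation}
By \eqref{flow}, $Q_t$ is bounded on each $C_b^k$, locally uniformly in $t$. Moreover, for each $k$ and $|\zeta|=k$,
\begin{equation}\label{comm}
\|\p^\zeta Q_tF-P_t\p^\zeta F\|_\infty\le o(1)\|F\|_k\quad\text{as }t\to0,
\end{equation}
where $o(1)$ does not depend on $F$.

\begin{proposition}\label{smooth}
Assume {\rm(\textbf D)} and {\rm(\textbf{UH}$_r$)}. For $f,F\in C_b^\infty$, $0\le j\le k$ and $t\in(0,1]$,
\begin{equation}\label{grad}
\|P_tf\|_k\le Ct^{-(k-j)r/\alpha}\|f\|_j,\qquad\|P_t\mathcal DF\|_k\le Ct^{-(k+l)r/\alpha}\|F\|_\infty .
\end{equation}
Moreover, $\rho$ is smooth in $(t,x,y)$ and satisfies \eqref{ker}.
\end{proposition}
\begin{proof}
Apply Lemma \ref{DFl} to the $k$-th derivatives of the components of $F$, and use \eqref{comm}. After decreasing $c$ and $t_0$, we get
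$$
[Q_tF]_{k+1}\le(1-c)[F]_{k+1}+Ct^{-r/\alpha}\|F\|_k,\qquad t\le t_0 .
$$
Choose $q\in(0,1)$ with $q_1:=(1-c)q^{-r/\alpha}<1$. The function $\phi(t):=t^{r/\alpha}[Q_tF]_{k+1}$ is bounded on $(0,t_0]$. Writing $Q_t=Q_{(1-q)t}Q_{qt}$, we find
$$
\phi(t)\le q_1\phi(qt)+C\|F\|_k .
$$
Taking the supremum over $t\le t_0$ gives $\phi\le C\|F\|_k$. Hence $\|Q_tF\|_{k+1}\le Ct^{-r/\alpha}\|F\|_k$ for $t\le1$. Splitting $[0,t]$ into equal parts, we obtain
$$
\|Q_tF\|_k\le Ct^{-(k-j)r/\alpha}\|F\|_j .
$$
The case $l=0$ is the first estimate in \eqref{grad}, and the second follows from \eqref{inter}.

We can write $e_\xi=\mathcal DF$ with $\|F\|_\infty\le C|\xi|^{-l}$, for any $l$. So \eqref{grad} and the semigroup property give the hypothesis of Lemma \ref{four}, and $\rho$ is smooth. Estimate \eqref{ker} follows from \eqref{grad} by duality.
\end{proof}

\begin{remark}\rm
In the proof of \eqref{grad}, Lemma \ref{stay} is applied only to combinations of the fields $V_w$, $w\in\bigcup_r\cW_r$. So \eqref{grad} remains true for unbounded $b$, provided that $\nabla b$, $\sigma$ and all these fields belong to $C_b^\infty$. This covers linear drifts with constant $\sigma$.
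\end{remark}

The next lemma is the source of all our quantitative converse statements.

\begin{lemma}\label{sep}
For each $r\ge1$ there are $K,\delta_0>0$ with the following property. If $\delta\le\delta_0$, $x\in\R^d$, $|u|=1$ and
$$
\eps\ge K\Big(\sum_{w\in\cW_r}\delta^{\wt w}|u\cdot V_w(x)|+\delta^{r'}\Big),
$$
then $\|P_{\delta^\alpha}(x,\cdot)-P_{\delta^\alpha}(x+\eps u,\cdot)\|\ge3/5$.
\end{lemma}
\begin{proof}
Fix $\eta$ so large that, for small $\delta$, the two compound Poisson parts of the rescaled noise vanish with probability at least $9/10$. Let $\mathcal F$ be the finite set of functions $\pi_1(a)x_i$, where $a$ is a word of weight at most $r$, possibly empty, and $x_i$ is a coordinate function. For $y\in\R^d$, let $E(y)$ be the closed set of points $p$ for which there is $S\in G_1$ with
$$
|S|\le K_0,\qquad|f(p)-\pi_\delta(S)f(y)|\le K_0\delta^{r'}\quad\text{for all }f\in\mathcal F .
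$$
By Lemma \ref{stay} with $n=0$ and Chebyshev's inequality, we can fix $K_0$ so that $P_{\delta^\alpha}(y,E(y))\ge4/5$ for all $y$. It suffices to show that $E(x)$ and $E(x')$ are disjoint, where $x':=x+\eps u$.

Suppose that they have a common point, with corresponding elements $S$ and $S'$. The components of $f:=\pi_\delta(S'^{-1})\id$ are linear combinations of elements of $\mathcal F$ with bounded coefficients. So $\pi_\delta(S')f(x')=\pi_\delta(S)f(x)+O(\delta^{r'})$, and \eqref{hom} gives
$$
x'=\pi_\delta(SS'^{-1})\id(x)+O(\delta^{r'}).
$$
Since $S,S'\in G_1$, we have $SS'^{-1}=\e^a$ with $a\in\fg_0$ and $|a|\le C$. The vector field $Z:=a^\delta$ is $O(\delta)$ in every $C^k_b$. By \eqref{hom} again,
$$
\eps u=\sum_{1\le k\le r}\frac1{k!}\mathscr L_Z^k\id(x)+O(\delta^{r'}).
$$
The first term of the sum is $Z(x)$. For $k\ge2$,
$$
\mathscr L_Z^k\id(x)=Z(x)\cdot\nabla(\mathscr L_Z^{k-1}\id)(x)=O(\delta|Z(x)|).
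$$
For small $\delta$ we deduce first that $|Z(x)|\le2\eps+C\delta^{r'}$, and then that $\eps\le2|u\cdot Z(x)|+C\delta^{r'}$. But $|u\cdot Z(x)|\le C\sum_{w\in\cW_r}\delta^{\wt w}|u\cdot V_w(x)|$. This contradicts the hypothesis if $K$ is large.
\end{proof}

\section{Proof of Theorem \ref{T1}}

Fix $x$. Let $O'\Subset O$ be small balls centred at $x$. If $r:=r(x)<\infty$, we take $O$ so small that $r(\cdot)\le r$ on $\bar O$. Replace $b,\sigma$ by compactly supported smooth coefficients that agree with them near $\bar O$. Replace $\nu_\alpha$ by its restriction to $\{|z|\le R\}$, with $R$ so small that (\textbf D) holds. Denote the resulting process by $\hat X$ and its semigroup by $\hat P$. If $r<\infty$, let $\tilde P$ be the semigroup obtained from $\hat P$ by Lemma \ref{loc}.

These processes agree with $X$ until it leaves $O$ or $L$ makes a jump larger than $R$. By \eqref{exit}, for $x'\in O'$,
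\begin{equation}\label{near}
\|P_s(x',\cdot)-\hat P_s(x',\cdot)\|\le Cs,\qquad\|P_s(x',\cdot)-\tilde P_s(x',\cdot)\|\le Cs .
\end{equation}

\smallskip\noindent
\textbf{(1)} We prove (i). By Proposition \ref{smooth}, $\tilde P$ has a smooth kernel. For $s<t$, the measure $\tilde P_s(x,\cdot)P_{t-s}$ is absolutely continuous by Lemma \ref{ac}. By \eqref{near}, it lies within $Cs$ of $P_t(x,\cdot)$. Letting $s\to0$ shows that $P_t(x,\cdot)$ has a density.

Markov kernels contract total variation. So for $x'\in O'$ and $|h|<s<t$,
\begin{align*}
\|P_{t+h}(x',\cdot)-P_t(x,\cdot)\|&\le\|P_{s+h}(x',\cdot)-P_s(x,\cdot)\|\\
&\le Cs+\|\tilde P_{s+h}(x',\cdot)-\tilde P_s(x,\cdot)\|.
\end{align*}
By Scheff\'e's lemma, the last term tends to zero as $(h,x')\to(0,x)$. Since $s$ is arbitrary, (i) follows.

\smallskip\noindent
\textbf{(2)} We prove (ii). Consider the Lie algebra generated by the analytic fields $\p_t+b$ and $V_\beta$, $\beta\ne0$, near $(0,x)\in\R^{1+d}$. It is spanned by $\p_t+b$ and the $V_w$, $w\in\bigcup_r\cW_r$, so its values at $(0,x)$ span a space of dimension at most $d$. By Nagano's theorem \cite{Na}, a Lie algebra of analytic vector fields has an integral manifold through every point. After shrinking $O$, we therefore have a relatively closed submanifold $M\ni(0,x)$ of $(-t_1,t_1)\times O$, of dimension at most $d$, to which all these fields are tangent. As $\p_t+b$ is tangent to $M$, the slices $M_t:=\{y:(t,y)\in M\}$ are submanifolds of dimension less than $d$. In particular they are null sets.

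Let $y\in M_t\cap O'$ and $|z|\le R$. The curve $y(s):=\gamma_{sz}^{-1}(\gamma_z(y))$, $0\le s\le1$, satisfies
$$
y(1)=y,\qquad y(0)=\gamma_z(y),\qquad\dot y(s)=-s^{-1}Y_{sz}(y(s)).
$$
If $R$ is small, the curve stays in $O$. The field $s^{-1}Y_{sz}$ is a convergent series in the $V_\beta$, so it is tangent to $M_t$. Hence $\gamma_z(y)\in M_t$.

Now remove from the noise of $\hat X$ the jumps smaller than $\eps$. By symmetry no drift correction arises. The graph of the resulting process consists of integral curves of $\p_t+b$ and finitely many jumps, so it stays in $M$ as long as the process stays in $O'$. As $\eps\to0$ these processes converge to $\hat X$, uniformly on bounded time intervals and in probability. Since $M$ is relatively closed, \eqref{exit} and \eqref{near} give
$$
P_t(x,M_t)\ge1-Ct,\qquad t<t_1 .
$$
So $P_t(x,\cdot)$ has no density for small $t$. By Lemma \ref{ac}, $P_t1_{M_t}=0$ almost everywhere. This function is positive at $x$, so it is discontinuous there.

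\smallskip\noindent
\textbf{(3)} We prove (iii). Let $r=r(x)<\infty$. By \eqref{near} and \eqref{ker} for $\tilde P$,
$$
\|P_t(x,\cdot)-P_t(x',\cdot)\|\le Ct+C|x-x'|t^{-r/\alpha},\qquad x'\in O'.
$$
This gives $\Lambda_t(x)\ge ct^{r/\alpha}$ for small $t$. For the upper bound, choose a unit vector $u$ orthogonal to all $V_w(x)$ with $w\in\cW_r$ and $\wt w<r$. Lemma \ref{sep} applies to $\hat P$ with $\eps=C\delta^r$. Together with \eqref{near} it gives $\Lambda_t(x)\le Ct^{r/\alpha}$ for small $t$.

If $r(x)=\infty$, take any $r\ge1$ and choose $u$ orthogonal to all $V_w(x)$, $w\in\cW_r$. The same argument gives $\Lambda_t(x)\le Kt^{r'/\alpha}$ for small $t$. \qed

\section{Proofs of Theorems \ref{T2} and \ref{T3}}

We begin with the converse statements in both theorems. In Theorem \ref{T3}, interpolation with $\|P_tf\|_\infty\le\|f\|_\infty$ lets us assume $\theta<1$. In Theorem \ref{T2} we put $\theta=1$. In either case the hypothesis gives
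$$
\|P_{\delta^\alpha}(x,\cdot)-P_{\delta^\alpha}(x',\cdot)\|\le C\big(|x-x'|\delta^{-r}\big)^\theta .
$$
The left side is thus at most $1/2$ when $|x-x'|=c\delta^r$, for a suitable $c>0$. By Lemma \ref{sep}, for all $x$, $|u|=1$ and $\delta\le\delta_0$,
$$
c\delta^r<K\sum_{w\in\cW_r}|u\cdot V_w(x)|+K\delta^{r'} .
$$
Fixing $\delta$ with $K\delta^{r'}\le c\delta^r/2$, we obtain (\textbf{UH}$_r$).

\begin{proof}[Proof of Theorem \ref{T2}]
For (i), it remains to show that $\rho_t\in C_b^\infty$. For $t\le1$ this follows from \eqref{ker} and the embedding $W^{d,1}(\R^d)\subset L^\infty$. For $t>1$ we use in addition $\rho_t(\cdot,y)=P_{t-1}\rho_1(\cdot,y)$ and the boundedness of $P_{t-1}$ on $C_b^k$.

For (ii), put $r:=\sup_xr(x)$. Fix $N,l\in\N$, and let $(t,x)$ range over a compact subset of $(0,\infty)\times\R^d$. The jumps of $X$ are bounded. Hence, if the ball $O$ is large enough, the process must make $N$ successive displacements of size at least one in order to leave $O$. By \eqref{exit} and the strong Markov property, it does so before time $s$ with probability at most $Cs^N$. Let $\tilde P$ be given by Lemma \ref{loc} for this ball.

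For small $s$ put $g:=P_{t-s}e_\xi$. Then $|g|\le1$. By \eqref{inter}, $g=\mathcal DF$ with $F\in C_b^\infty$ and $\|F\|_\infty\le C|\xi|^{-l}$. Applying \eqref{grad} to $\tilde P$, we get
$$
|P_te_\xi(x)|=|P_sg(x)|\le Cs^N+|\tilde P_sg(x)|\le Cs^N+Cs^{-lr/\alpha}|\xi|^{-l}.
$$
Take $s=|\xi|^{-\alpha/(2r)}$. As $N$ and $l$ are arbitrary, Lemma \ref{four} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Assume (\textbf{UH}$_r$). We write $\|\cdot\|_{(\theta)}$ for the norm of $\sC^\theta$, and let $\sC^0$ denote the bounded Borel functions. We use the identities
$$
(C_b,C_b^k)_{\vartheta,\infty}=\sC^{\vartheta k},\qquad(C_b,\sC^{\theta_1})_{\vartheta,\infty}=\sC^{\vartheta\theta_1},\qquad(\sC^{\theta_0},\sC^{\theta_1})_{\vartheta,\infty}=\sC^{(1-\vartheta)\theta_0+\vartheta\theta_1},
$$
valid for $\vartheta\in(0,1)$ and $0<\theta_0<\theta_1$; see \cite{Lu2}.

\smallskip\noindent
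\textbf{(1)} Let $P^0$ be the semigroup with jumps restricted to $|z|\le R$, where $R$ is so small that (\textbf D) holds. By mollification, the first estimate in \eqref{grad} extends to $f\in C_b^j$. By \eqref{ker}, for $j=0$ it extends to $f\in\sC^0$. Interpolating first in the source space and then in the target space, we obtain
\begin{equation}\label{P0}
\|P_t^0f\|_{(\theta)}\le Ct^{-(\theta-\theta')r/\alpha}\|f\|_{(\theta')},\qquad0\le\theta'\le\theta,\ t\le1 .
\end{equation}
Put $\lambda:=\nu_\alpha(|z|>R)$ and $\mathcal Bg:=\int_{|z|>R}g\circ\gamma_z\,\nu_\alpha(\dif z)$. Conditioning on the first large jump gives
\begin{equation}\label{duh}
P_{t+h}f=\e^{-\lambda h}P^0_hP_tf+\int_0^h\e^{-\lambda s}P_s^0\mathcal BP_{t+h-s}f\,\dif s .
\end{equation}
Since $\|\nabla\gamma_z\|_\infty+\|\nabla^2\gamma_z\|_\infty\le C(1+|z|)$, the chain rule shows that
\begin{equation}\label{comp}
\|g\circ\gamma_z\|_{(\theta')}\le C(1+|z|)^{\theta'}\|g\|_{(\theta')},\qquad\theta'\in[0,2)\setminus\{1\}.
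\end{equation}
So $\mathcal B$ is bounded on $\sC^{\theta'}$ for $\theta'\in[0,\alpha)\setminus\{1\}$.

Suppose that \eqref{hol} holds for such a $\theta'$, and let $\theta'<\theta<\theta'+\alpha/r$. Use \eqref{duh} with $t$ and $h$ both replaced by $t/2$, together with \eqref{P0}. The singularity $s^{-(\theta-\theta')r/\alpha}$ is integrable, so \eqref{hol} holds for $\theta$. Starting from $\theta'=0$, we reach every $\theta<\theta_*:=\alpha+\alpha/r$ in finitely many steps.

\smallskip\noindent
\textbf{(2)} It remains to treat $\theta_*$. Fix $\theta_1\ne1$ with $\alpha<\theta_1<\theta_*\wedge2$, and let $g\in\sC^{\theta_1}$. Split the integral $\mathcal Bg$ at $|z|=a\ge R$. The outer part has supremum norm at most $Ca^{-\alpha}\|g\|_\infty$. By \eqref{comp}, the inner part has $\sC^{\theta_1}$-norm at most $Ca^{\theta_1-\alpha}\|g\|_{(\theta_1)}$. By the $K$-method,
$$
\|\mathcal Bg\|_{(\alpha)}\le C\|g\|_{(\theta_1)} .
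$$
Note that $\theta_*r/\alpha=r+1$. So step (1) gives
$$
H:=\sup_{s\le t/2}\|\mathcal BP_{t-s}f\|_{(\alpha)}\le Ct^{-r-1}\|f\|_\infty .
$$
Split $\int_0^{t/2}\e^{-\lambda s}P_s^0\mathcal BP_{t-s}f\,\dif s$ at $s=\tau\wedge(t/2)$, where $\tau>0$. By \eqref{P0}, the first part has $\sC^\alpha$-norm at most $C\tau H$, and the second has $\sC^{\alpha+2\alpha/r}$-norm at most $C\tau^{-1}H$. Hence the integral has norm at most $CH$ in
$$
(\sC^\alpha,\sC^{\alpha+2\alpha/r})_{1/2,\infty}=\sC^{\theta_*}.
$$
The remaining term $P^0_{t/2}P_{t/2}f$ is bounded by \eqref{P0}.
\end{proof}

\section{Proof of Theorem \ref{T4}}

\subsection{Optimality of the exponent}
We use coordinates $(y_1,y_2,v_1,v_2)$. Let $\vartheta:\R\to[0,1]$ be smooth and $2\pi$-periodic, with $\vartheta=0$ on $[-\frac12,\frac12]$ and $\vartheta(\pm\frac\pi2)=1$. Put
$$
b:=(\sin^kv_1,\ \sin v_2,\ 0,\ 0),\qquad\sigma:=\mathrm{diag}\big(\vartheta(v_1),\ \sin y_1+2\vartheta(v_2),\ 1,\ 1\big).
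$$
The fields $\p_{v_1}$ and $\p_{v_2}$ are columns of $\sigma$. Where $\cos v_1\ne0$, one of the brackets $(\mathrm{ad}\,\p_{v_1})^jb$, $1\le j\le k$, is a nonzero multiple of $\p_{y_1}$. Where $\cos v_2\ne0$, the bracket $[\p_{v_2},b]$ is a nonzero multiple of $\p_{y_2}$. At the remaining points these directions are supplied by $\sigma$. By periodicity, (\textbf{UH}$_r$) holds with $r=k+\alpha$. If $k=1$, then \eqref{ZUH} holds with $j_0=2$.

Suppose that $P_{t_0}$ maps $C_b$ into $\sC^\theta$ with $\theta>\alpha+\alpha/r$. We may assume $\theta<3$. By the closed graph theorem and the semigroup property, the operators $P_t:C_b\to\sC^\theta$, $t\ge t_0$, are uniformly bounded.

\smallskip\noindent
\textbf{(1)} The coefficients do not depend on $y_2$. So for $f=\e^{\mathrm i\kappa y_2}$ we have $P_tf=\e^{\mathrm i\kappa y_2}W(t,y_1,v)$, where $W$ is periodic in $(y_1,v)$. The increments of $X$ over bounded times are tight, uniformly in the starting point. We can therefore fix $\kappa>0$ so small that $|W-1|\le\frac12$ for $t\in[t_0,t_0+1]$.

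Take $0\le\psi\in C_c^\infty(t_0,t_0+1)$ with integral $1$, and put $p:=\int\psi W\dif t$ and $q:=-\int\psi'W\dif t$. Then $p,q\in\sC^\theta$ and $|p-1|\le\frac12$. By \eqref{duh}, $\p_tP_tf=\cL P_tf$ in the sense of distributions. On the set $|v_1|,|v_2|<\frac12$ this gives, with $a:=\kappa\sin y_1$ and a constant $c_1>0$,
\begin{equation}\label{eqp}
q=\sin^kv_1\,\p_{y_1}p+\mathrm i\kappa\sin v_2\,p-c_1(a^2-\Delta_v)^{\alpha/2}p .
\end{equation}
Let $\bar p(y_1)$ be the mean of $p$ over $v\in(\R/2\pi\mathbb Z)^2$. On the torus, $\|\e^{\tau\Delta_v}p-\bar p\|_\infty\le C\e^{-\tau}$. By subordination,
\begin{align}
(a^2-\Delta_v)^{\alpha/2}p-(-\Delta_v)^{\alpha/2}p&=c_\alpha\int_0^\infty(1-\e^{-\tau a^2})\,\e^{\tau\Delta_v}p\,\frac{\dif\tau}{\tau^{1+\alpha/2}}\nonumber\\
&=|a|^\alpha\bar p+O(a^2).\label{sub}
\end{align}

\smallskip\noindent
\textbf{(2)} Take $h\in C_c^\infty(-\frac12,\frac12)$ with integral $1$. Since $|y|^\alpha$ is not a polynomial, there is $g\in C_c^\infty(\R)$ with $\int y^jg\,\dif y=0$ for $j=0,1,2$ and $\int|y|^\alpha g\,\dif y=1$. We test \eqref{eqp} against
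$$
\varphi_\delta:=\delta^{-r}g(y_1/\delta^r)\cdot\delta^{-1}h(v_1/\delta)h(v_2).
$$
By the vanishing moments, integrating a $\sC^\theta$-function in $y_1$ against $\delta^{-r}g(y_1/\delta^r)$ or $\delta^{-r}g'(y_1/\delta^r)$ gives $O(\delta^{r\theta})$, uniformly in $v$. Hence:
\begin{itemize}
\item the terms $q$ and $\sin v_2\,p$ contribute $O(\delta^{r\theta})$;
\item the term $\sin^kv_1\,\p_{y_1}p$ contributes $O(\delta^{k-r+r\theta})=O(\delta^{r\theta-\alpha})$;
\item the term $(-\Delta_v)^{\alpha/2}p$ contributes $O(\delta^{r\theta-\alpha})$, because $(-\Delta_v)^{\alpha/2}$ applied to $\delta^{-1}h(v_1/\delta)h(v_2)$ has $L^1$-norm $O(\delta^{-\alpha})$.
\end{itemize}
By \eqref{sub}, we are left with
$$
\kappa^\alpha\delta^{r\alpha}\big(\bar p(0)+o(1)\big)=O(\delta^{r\theta-\alpha})+O(\delta^{2r}).
$$
Both exponents on the right exceed $r\alpha$. So $\bar p(0)=0$, which contradicts $|p-1|\le\frac12$. This proves (i).

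\subsection{An unbounded kernel}
Let $x_*:=(1,1,0)$ and $D:=B(x_*,\frac14)$. Choose smooth functions $\vartheta,\chi\ge0$ such that $\vartheta$ vanishes exactly on $\bar D$, $\chi=1$ near $\bar D$, and $\vartheta=1$, $\chi=0$ outside $B(x_*,\frac12)$. Put
$$
\sigma(x)z:=\vartheta(x)z+\chi(x)z_1x,\qquad b(x):=\chi(x)(0,1,x_2^2).
$$
Off $\bar D$ we have $\det\sigma=\vartheta^2(\vartheta+\chi x_1)>0$. On $\bar D$ all derivatives of $\vartheta$ vanish, so the first columns of $B_1,B_2,B_3$ are
$$
(x_1,x_2,x_3),\qquad(0,1,-x_2^2),\qquad(0,0,-4x_2).
$$
They are linearly independent. Hence \eqref{ZUH} holds with $j_0=3$.

Let $X$ start at $0$. Let $E,E'$ be disjoint open sets, let $E''\subset E'$, and let $0<h\le s$. At most one jump from $E$ into $E''$ can be followed by a path that stays in $E'$ until time $s$. The compensation formula and the strong Markov property therefore give
\begin{equation}\label{one}
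\begin{split}
\Pr(X_s\in E')\ge{}&\int_{s-h}^s\Pr(X_u\in E)\,\dif u\cdot\inf_{y\in E}\nu_\alpha\{z:\gamma_z(y)\in E''\}\\
&\times\inf_{y\in E''}\Pr\big(X_u(y)\in E'\text{ for all }u\le h\big).
\end{split}
\end{equation}
In $B(0,\frac14)$ the process moves like $L$, so it stays in this ball until time $t$ with positive probability. Apply \eqref{one} with $E=B(0,\frac14)$, $E''=B(x_*,\frac18)$, $E'=D$ and a small fixed $h$. We get $\inf_{t/2\le s\le t}\Pr(X_s\in D)>0$.

Next apply \eqref{one} with $s=t$, $E=D$, $E''=B(0,\eps)$, $E'=B(0,2\eps)$ and $h=\eps^\alpha$. For $y\in D$ we have $\gamma_z(y)=(1+z_1)y$, so the second factor is at least $c\eps$. The third factor is bounded below, by scaling. Thus
$$
\Pr(|X_t|<2\eps)\ge c\,\eps^{1+\alpha}\quad\text{for small }\eps.
$$
Since $1+\alpha<3$, the density is essentially unbounded near $0$. This proves (ii).

\subsection{Failure without uniformity}
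In coordinates $(y,v)$, let $\sigma=\mathrm{diag}(0,1)$ and $b=(\tanh v,0)$. The fields $\p_v$ and $[b,\p_v]=-\cosh^{-2}(v)\,\p_y$ span $\R^2$ everywhere. The solution started at $0$ is $(y_t,v_t)$, where $v$ is a one-dimensional stable process and $y_t=\int_0^t\tanh v_s\,\dif s\le t$.

For small $\eps$ put $M:=\log(1/\eps)$, and consider the following event. The part of $v$ with jumps of size at most $1$ stays in $[-1,1]$ up to time $t$. There are exactly two larger jumps: one in $(0,\eps)$ with size in $[M+1,M+2]$, and one in $(t-\eps,t)$ with size in $[-M-2,-M-1]$. This event has probability at least $c\eps^2M^{-2-2\alpha}$. On it $|v_t|\le2$, and $\tanh v_s\ge1-2\eps^2$ for $s\in[\eps,t-\eps]$. So
$$
\Pr\big(y_t\ge t-5\eps,\ |v_t|\le2\big)\ge c\,\eps^2M^{-2-2\alpha}.
$$
A $C^2$ density that vanishes for $y>t$ would make the left side $O(\eps^3)$. This proves (iii). \qed

\end{document}
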